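# Uniformization of spherical CR circle bundles and the Toledo invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** To a holomorphic line bundle $L$ over a Riemann surface of genus $g>1$, together with a holomorphic map $L\to K$, we attach a spherical CR circle bundle which bounds a complex hyperbolic disc bundle. We deduce that, for all $n\ge2$, every connected component of the space of representations of a closed surface group in $PU(n,1)$ contains a convex cocompact representation. We also obtain spherical CR uniformizations of all circle bundles with $|e|\le 2g-2$ and of all Seifert fibred homology spheres.

## 1. Introduction

This paper concerns discrete and faithful actions of surface groups on the complex ball. Let $V=\mathbb C^{n+1}$ carry a hermitian form $\langle\,,\rangle$ of signature $(n,1)$, and let $B^n\subset P(V)$ be the set of negative lines. We give $B^n$ the metric of holomorphic sectional curvature $-4$, so that $\cosh d([v],[v'])=|\langle v,v'\rangle|$ when $\langle v,v\rangle=\langle v',v'\rangle=-1$.

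Let $\Sigma$ be a closed oriented surface of genus $g>1$. Given $\rho:\pi_1\Sigma\to PU(n,1)$, choose an equivariant smooth map $f:\widetilde\Sigma\to B^n$. The pullback of the canonical bundle descends to $\Sigma$, and the Toledo invariant is
$$\tau(\rho)=\tfrac{2}{n+1}\deg f^*K_{B^n}.$$
It satisfies $|\tau|\le 2g-2$ (see [To]). We call $\rho$ *convex cocompact* if it is faithful and its orbit maps are quasi-isometric embeddings. Such a representation is discrete.

For $n=1$, only the extremal values of $\tau$ are taken by discrete and faithful representations. For $n=2$, the question of which values are taken goes back to Goldman, Kapovich and Leeb [GKL] (see also [PP], [Ka]). We answer it for every $n\ge2$.

**Theorem A.** *Let $n\ge2$ and $g\ge2$. Every $\tau\in\frac2{n+1}\mathbb Z$ with $|\tau|\le 2g-2$ is the Toledo invariant of a convex cocompact representation $\pi_1\Sigma\to PU(n,1)$.*

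**Corollary B.** *For $n\ge2$, every connected component of $\mathrm{Hom}(\pi_1\Sigma,PU(n,1))$ contains a nonempty open set of convex cocompact representations.*

For $n=2$ we also determine the quotients. Write $\Omega\subset S^3$ for the domain of discontinuity of a discrete group $G\subset PU(2,1)$. A closed 3-manifold is *uniformizable* if it is diffeomorphic to $\Omega/G$ for some $G$ acting freely on $\Omega$.

**Theorem C.** *Let $X$ be a closed Riemann surface of genus $g\ge2$, and let $e$ be an integer with $1-g\le e\le 2g-2$. There is a convex cocompact $\rho:\pi_1X\to PU(2,1)$, with image $G$, such that:*

1. *$M=B^2/G$, with its complex orientation, is the disc bundle over $X$ of Euler number $e$, and $\Omega/G$ is the associated circle bundle.*
2. *The projection $M\to X$ is holomorphic, and its fibres are complex geodesics.*
3. *$\tau(\rho)=\frac23(2g-2-e)$.*
4. *If $e>1-g$, then $M$ is Stein.*

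Reversing the orientation changes the sign of $e$. Hence, as a smooth manifold, every disc bundle with $|e|\le 2g-2$ is complex hyperbolic. Up to orientation, this is the existence half of the complex version of the Gromov–Lawson–Thurston conjecture ([GLT], [AGG], [BG]). The same construction works over orbifolds.

**Corollary D.** *(1) A closed orientable Seifert manifold over an orientable hyperbolic orbifold of Euler characteristic $\chi$ is uniformizable whenever its Euler number satisfies $|e|\le|\chi|/2$.*

*(2) Every Seifert fibred integral homology sphere is uniformizable.*

A related construction is due to Cheng and Tsai [CT]. They turn a negative holomorphic line bundle $L$ over $X$ into a spherical CR circle bundle by solving for a canonical hermitian metric. They then recover $L$ from the CR structure, and so obtain the Picard variety as a parameter space. The holonomy of their structures preserves a complex geodesic, so only the extremal Toledo invariant arises in this way.

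Our construction and parametrization parallel theirs, with one more datum, a holomorphic bundle map $b:L\to K$ to the canonical bundle of $X$. Call $(L,b)$ *admissible* if either $b=0$ and $\deg L=1-g$, or $b\ne0$ and $\deg L>1-g$. An admissible pair has a canonical hermitian metric, and its unit circle bundle $S(L,b)$ has a canonical spherical CR structure. For $b=0$ this is the structure of [CT].

The resulting CR manifolds have an intrinsic description. Recall that a chain in $S^3$ is the boundary of a complex geodesic. A *chain fibration* over $X$ is a spherical CR 3-manifold $S$ with a circle bundle projection $S\to X$ which is a CR map, such that each fibre has trivial holonomy and develops diffeomorphically onto a chain. Isomorphisms are CR diffeomorphisms covering the identity of $X$.

**Theorem E.** *The map $(L,b)\mapsto S(L,b)$ is a bijection from isomorphism classes of admissible pairs to isomorphism classes of chain fibrations over $X$. In particular, every chain fibration is uniformizable and has $1-g\le e\le2g-2$, where $e=\deg L$.*

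The two cases compare as follows.

| | $b=0$ (as in [CT]) | $b\neq0$ |
|---|---|---|
| Euler number | $e=1-g$ | $1-g<e\le 2g-2$ |
| canonical metric | constant curvature | Toda system |
| parameter space | $\mathrm{Pic}^{1-g}(X)$ | $\mathrm{Sym}^{2g-2-e}(X)$ |
| Toledo invariant | $2g-2$ | $\frac23(2g-2-e)$ |

We now describe the earlier results known to us, all for $n=2$. The even integers $\tau$ were realized in [GKL]. Anan'in, Grossi and Gusevskii [AGG] and Gaye [Ga] obtained further values, in particular genera, from explicit fundamental domains. The relation in Theorem C(3) appears in [AGG], with the opposite sign convention. The trivial bundle in genus 2 is due to Anan'in and Gusevskii [AG], and Botós and Grossi [BG] found many more bundles from triangle groups with computer assistance. Bronstein [Br] realized $|\tau|=2g-2-\frac23d$ when $g$ is large compared with $d$. For uniformizations of other 3-manifolds see [Sc].

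Several of our tools come from elsewhere. The connections in section 2 are those of systems of Hodge bundles in the sense of Hitchin [Hi] and Simpson [Si]. For $n=2$ they belong to the superminimal surfaces classified by Loftin and McIntosh [LM], so what is at issue here is their discreteness. Building developing maps from Higgs bundles goes back to Baraglia [Ba]. The gradient argument in Lemma 3.1 adapts an idea which Filip [Fi] introduced for variations of Hodge structure of weight 3.

Section 2 constructs the canonical metrics and the connection. In section 3 we show that the connection foliates the ball by hyperplanes, and we deduce Theorem C and Corollary D. Section 4 proves Theorem A and Corollary B, using a lemma on vector bundles which is deferred to Appendix A. Theorem E is proved in section 5.

We do not address the necessity of the inequality $|e|\le2g-2$. Nor do we obtain the range $2-2g\le e<1-g$ with the complex orientation; by Theorem E, it cannot be reached with chain fibrations.

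## 2. Canonical metrics and projectively flat connections

Let $\Gamma$ be a cocompact Fuchsian group acting on the unit disc $\Delta$, possibly with torsion, and put $X=\Delta/\Gamma$. Bundles, sections and metrics on $X$ are understood as $\Gamma$-equivariant objects on $\Delta$. We write $\partial=\partial/\partial z$, $\bar\partial=\partial/\partial\bar z$ and $k=\deg K=-\chi(X)>0$.

Let $N$ be a hermitian holomorphic vector bundle of rank $n-1$ on $X$. Let $b\,dz$ be a holomorphic section of $K\otimes N^*$, and let $\lambda|dz|^2$ be a conformal metric. Denote the metric of $N^*$ by $(\,,)$, linear in the first variable, and its Chern connection by $\nabla$. Put $\mu=(b,b)$ and
$$E=K\oplus\mathcal O\oplus N^*.$$
Let $f_1=dz$ and $f_0=1$ be the frames of the first two summands. Give $E$ the hermitian form of signature $(n,1)$ for which the summands are orthogonal, $\langle f_1,f_1\rangle=1/\lambda$, $\langle f_0,f_0\rangle=-1$, and $\langle\,,\rangle=(\,,)$ on $N^*$. For sections $\sigma$ of $N^*$, define
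$$
\begin{aligned}
D_zf_1&=-(\partial\log\lambda)f_1+f_0, & D_{\bar z}f_1&=0,\\
D_zf_0&=b, & D_{\bar z}f_0&=\lambda f_1,\\
D_z\sigma&=\nabla_z\sigma, & D_{\bar z}\sigma&=\nabla_{\bar z}\sigma+(\sigma,b)f_0.
\end{aligned}\tag{2.1}
$$
Invariantly, $D$ is the Chern connection of $E$ plus $\theta+\theta^*$. Here $\theta f_1=f_0\,dz$, $\theta f_0=b\,dz$, $\theta|_{N^*}=0$, and the adjoint is taken for the definite metric obtained by changing the sign on $\mathcal O$. So $D$ is a $\Gamma$-invariant connection, and (2.1) shows that it preserves $\langle\,,\rangle$.

Using $\nabla_{\bar z}b=0$, we compute the curvature $R=[D_z,D_{\bar z}]$:
$$
Rf_1=(\partial\bar\partial\log\lambda-\lambda)f_1,\qquad Rf_0=(\lambda-\mu)f_0,\qquad R\sigma=[\nabla_z,\nabla_{\bar z}]\sigma+(\sigma,b)b.\tag{2.2}
$$
We say that $D$ is projectively flat if $R$ is scalar.

Suppose now that $n=2$ and $N=L$ is a line bundle. Let $h$ be the squared norm of a holomorphic frame of $L$. Then $\mu=|b|^2/h$, and $[\nabla_z,\nabla_{\bar z}]=\partial\bar\partial\log h$ on $L^*$. By (2.2), $D$ is projectively flat exactly when
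$$
\partial\bar\partial\log\lambda=2\lambda-\mu,\qquad \partial\bar\partial\log h=\lambda-2\mu.\tag{2.3}
$$
For $b=0$ these equations ask for a hyperbolic metric on $X$ and a metric of constant curvature on $L$, as in [CT, Proposition 2.1].

Over an orbifold, we call $(L,b)$ admissible if $b=0$ and $\deg L=-k/2$, or $b\ne0$ and $\deg L>-k/2$.

**Proposition 2.1.** *The system (2.3) has a solution if and only if $(L,b)$ is admissible. The solution is unique, except that for $b=0$ the metric $h$ may be multiplied by a constant.*

*Proof.* Put $m=\deg L$. Integrating (2.3) over $X$ against $dx\,dy/\pi$ gives
$$k=\frac1\pi\int(2\lambda-\mu),\qquad m=\frac1\pi\int(2\mu-\lambda).$$
Hence $k+2m=\frac3\pi\int\mu$, so admissibility is necessary.

For the converse, choose a conformal metric $\lambda_0$ of constant curvature with $\partial\bar\partial\log\lambda_0=k\lambda_0$. Then $d\nu=\lambda_0\,dx\,dy/\pi$ is a probability measure on $X$. By solving a linear Poisson equation, choose a metric $h_0$ on $L$ with $\partial\bar\partial\log h_0=-m\lambda_0$.

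If $b=0$ and $m=-k/2$, then $(\frac k2\lambda_0,h_0)$ solves (2.3). The first equation determines $\lambda$, by uniqueness of the hyperbolic metric. The second then determines $h$ up to a constant.

Let $b\ne0$ and $k+2m>0$, so that $2k+m>0$ as well. Suppose first that $\Gamma$ is torsion-free. Write
$$\lambda=e^u\lambda_0,\qquad h=e^{-v}h_0,\qquad \beta=|b|^2/(h_0\lambda_0),\qquad \square=\lambda_0^{-1}\partial\bar\partial.$$
Then (2.3) is equivalent to
$$
\square(2u+v)=3e^u-(2k+m),\qquad \square(u+2v)=3\beta e^v-(k+2m).\tag{2.4}
$$
These are the Euler–Lagrange equations of the functional
$$
I=\int_X\Big[\frac{|\partial u|^2+\mathrm{Re}(\partial u\,\bar\partial v)+|\partial v|^2}{\lambda_0}+3e^u+3\beta e^v-(2k+m)u-(k+2m)v\Big]d\nu
$$
on $H^1(X)\times H^1(X)$. By Trudinger's inequality, $e^u$ lies in every $L^p$ when $u\in H^1$, and $I$ is finite and differentiable.

Let $u_0,v_0$ be the averages of $u,v$. Since $b$ is holomorphic and nonzero, $\log\beta$ is integrable. Jensen's inequality therefore gives constants $c,c'>0$ with
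$$
I\ge c\big(\|du\|_2^2+\|dv\|_2^2\big)+\big(3e^{u_0}-(2k+m)u_0\big)+\big(c'e^{v_0}-(k+2m)v_0\big).
$$
Both $2k+m$ and $k+2m$ are positive, so $I$ is coercive. It is also strictly convex. Hence it has exactly one critical point, which is smooth by elliptic regularity.

If $\Gamma$ has torsion, apply this to a torsion-free normal subgroup of finite index. By uniqueness, the solution is $\Gamma$-invariant. ∎

We return to general $n$, and give $V^*$ the dual hermitian form.

**Lemma 2.2.** *Suppose $D$ is projectively flat. Then there are a homomorphism $\rho:\Gamma\to PU(n,1)$ and a trivialization $E\cong\Delta\times V^*$, preserving the forms up to a positive function, in which $\Gamma$ acts on $P(E^*)=\Delta\times P(V)$ diagonally through $\rho$. The sections $f_1,f_0$ become maps $\xi,\eta:\Delta\to V^*$, with $\xi$ holomorphic and*
$$
\xi'\equiv\eta \pmod{\xi},\qquad\langle\xi,\eta\rangle=0,\qquad\langle\xi,\xi\rangle>0,\qquad\langle\eta,\eta\rangle=-\lambda\langle\xi,\xi\rangle.\tag{2.5}
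$$

*Proof.* Choose a real function $\varphi$ on $\Delta$ with $\partial\bar\partial\varphi=\lambda-\mu$. By (2.2), the connection $D+\partial\varphi\,dz$ is flat. It preserves $e^\varphi\langle\,,\rangle$, and its parallel transport gives the trivialization. The induced flat connection on $P(E^*)$ does not depend on $\varphi$. It is therefore $\Gamma$-invariant, which gives $\rho$. The remaining assertions follow from the first line of (2.1) and the definition of the form. ∎

## 3. Foliating the ball by hyperplanes: Proof of Theorem C and Corollary D

Throughout this section $D$ is projectively flat. For $z\in\Delta$, put
$$H_z=\{[v]\in B^n:\xi(z)(v)=0\}.$$
This is a totally geodesic complex hyperplane. Let $d_\lambda$ be the distance of $\lambda|dz|^2$ on $\Delta$. It is complete, because $X$ is compact.

**Lemma 3.1.** *Each point $x\in B^n$ lies on $H_z$ for exactly one $z=p(x)$. Moreover,*
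$$d_\lambda(p(x),p(x'))\le d(x,x')\qquad\text{for all }x,x'\in B^n.\tag{3.1}$$

*Proof.* Write $x=[v]$ with $\langle v,v\rangle=-1$. Consider the holomorphic function $F(z)=\xi(z)(v)$, and put $s=|F|^2/\langle\xi,\xi\rangle$.

The covectors $\xi$ and $\eta$ are orthogonal, and the form is positive on their orthogonal complement. Expanding $\langle v,v\rangle=-1$ in a dual orthogonal basis, we get
$$
\frac{|\eta(v)|^2}{-\langle\eta,\eta\rangle}\ge1+s.\tag{3.2}
$$
At a zero of $F$ we have $F'=\eta(v)\ne0$. So the zeros of $F$ are isolated.

By (2.5), $\eta=\xi'-\langle\xi',\xi\rangle\xi/\langle\xi,\xi\rangle$. Hence $\partial s=\overline F\,\eta(v)/\langle\xi,\xi\rangle$, and (3.2) gives
$$|\partial s|^2\ge\lambda\,s(1+s).$$
Define $t\ge0$ by $\sinh^2t=s$. On $\{t>0\}$, the last inequality says that $|\mathrm{grad}\,t|\ge1$ in the metric $\lambda|dz|^2$.

Follow the vector field $-\mathrm{grad}\,t/|\mathrm{grad}\,t|^2$ from a point $z$. Its speed is at most 1, and $t$ decreases along it at unit rate. By completeness, the trajectory converges at time $t(z)$ to a zero $r(z)$ of $F$, and
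$$d_\lambda(z,r(z))\le t(z).\tag{3.3}$$
Put $r(z)=z$ when $F(z)=0$.

We claim that $r$ is locally constant. Let $z_0=r(z)$, and choose $\epsilon>0$ so that no other zero lies within $2\epsilon$ of $z_0$. By (3.3), $r=z_0$ on the open set $\{t<\epsilon,\ d_\lambda(\cdot,z_0)<\epsilon\}$. The trajectory of $z$ enters this set, and so do the trajectories of nearby points. This proves the claim. Since $\Delta$ is connected, $r$ is constant. Thus $F$ has exactly one zero $p(x)$.

Finally, let $x'=[v']$ with $\langle v',v'\rangle=-1$, and put $z=p(x')$. The orthogonal projection $v''$ of $v$ to $\ker\xi(z)$ has $\langle v'',v''\rangle=-(1+s(z))$. The reversed Schwarz inequality for negative vectors gives
$$\cosh d(x,x')=|\langle v'',v'\rangle|\ge\cosh t(z).$$
Together with (3.3), this proves (3.1). ∎

We now define the developing map. For $w\in N_z$, let $v(w)\in E_z^*=V$ be the functional which is $0$ on $f_1$, is $1$ on $f_0$, and equals $w$ on $N_z^*$. Put $\mathrm{Dev}(w)=[v(w)]$. This is an equivariant map from the total space of $N$ over $\Delta$ to $P(V)$.

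The number $\langle v(w),v(w)\rangle$ is a positive multiple of $|w|^2-1$. Hence $\mathrm{Dev}^{-1}(B^n)=\{|w|<1\}$. By (3.2), $\mathrm{Dev}$ maps the open unit ball of $N_z$ biholomorphically onto $H_z$.

**Proposition 3.2.** *The representation $\rho$ is convex cocompact. Let $\Omega\subset\partial B^n$ be its domain of discontinuity. Then $\mathrm{Dev}$ is a diffeomorphism from $\{|w|\le1\}$ onto $B^n\cup\Omega$, and $p:B^n\to\Delta$ is a holomorphic submersion. If $\Gamma$ is torsion-free, then*
$$\tau(\rho)=\tfrac2{n+1}(2g-2-\deg N).\tag{3.4}$$

*Proof.* The map $p$ is equivariant and surjective, so $\rho$ is faithful. By (3.1),
$$d(x,\rho(\gamma)x)\ge d_\lambda(p(x),\gamma\,p(x)).\tag{3.5}$$
Since $\Gamma$ acts properly and cocompactly on $(\Delta,d_\lambda)$, the orbit maps of $\rho$ are quasi-isometric embeddings.

At $v=v(w)$, the $z$-derivative of $\xi(z)(v)$ is $\eta(v)=1$. So near $[v(w)]$ the equation $\xi(z)(v)=0$ determines $z$ as a holomorphic function of $[v]$. The fibre coordinate is then recovered by restricting $v/\eta(v)$ to $N_z^*$. This gives a smooth local inverse of $\mathrm{Dev}$. Thus $\mathrm{Dev}$ is a local diffeomorphism on all of $N$, and $p$ is a holomorphic submersion.

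By Lemma 3.1, $\mathrm{Dev}$ maps $\{|w|<1\}$ bijectively onto $B^n$. It is also injective on $\{|w|\le1\}$. Otherwise two disjoint open sets would have a common image meeting $B^n$, and two points with $|w|<1$ would have the same image.

Hence $U=\mathrm{Dev}\{|w|\le1\}$ is an open subset of $\overline{B^n}$ on which $\rho(\Gamma)$ acts properly discontinuously and cocompactly. It follows that $U\subset B^n\cup\Omega$. The set $U/\rho(\Gamma)$ is compact and open in the connected Hausdorff space $(B^n\cup\Omega)/\rho(\Gamma)$. So $U=B^n\cup\Omega$.

For (3.4), take $f$ to be the image of the zero section. The complex bundle $f^*TB^n$ is an extension of $TX$ by $N$. Therefore $\deg f^*K_{B^n}=2g-2-\deg N$. ∎

For an admissible pair, we define $S(L,b)$ to be the unit circle bundle of the metric $h$ in Proposition 2.1, with the CR structure pulled back from $S^3$ by $\mathrm{Dev}$.

**Proposition 3.3.** *Let $\Gamma$ be torsion-free, and let $(L,b)$ be admissible with $b\ne0$. Then $B^2/\rho(\Gamma)$ is Stein.*

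*Proof.* Put $\lambda_P=(1-|z|^2)^{-2}$ and $q=\log(\lambda/\lambda_P)$, a function on $X$. By (2.3),
$$\partial\bar\partial q=2\lambda_P(e^q-1)-\mu.$$
Evaluating at a minimum gives $q\ge0$. If $q$ had a zero, the strong maximum principle would give $q\equiv0$, and then $\mu\equiv0$. Hence $\lambda\ge(1+\epsilon)^2\lambda_P$ for some $\epsilon>0$.

The metric $\lambda_P|dz|^2$ has curvature $-4$, so the critical exponent of $\Gamma$ for this metric is 2. By (3.5), the critical exponent of $\rho(\Gamma)$ is at most $2/(1+\epsilon)$. Dey and Kapovich [DK] proved that the quotient of the ball by a torsion-free convex cocompact group of critical exponent less than 2 is Stein. ∎

**Proof of Theorem C.** If $e=1-g$, take any $L$ of this degree and $b=0$. Otherwise choose an effective divisor $\mathfrak d$ of degree $2g-2-e$, and let $b$ be the inclusion of $L=K(-\mathfrak d)$ in $K$. In both cases $(L,b)$ is admissible, so Propositions 2.1 and 3.2 apply.

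Since $p$ is holomorphic and $\mathrm{Dev}$ is holomorphic on each fibre, $\mathrm{Dev}$ preserves the complex orientations. So the Euler number is $\deg L=e$. This gives (1)–(3), and (4) is Proposition 3.3. ∎

**Proof of Corollary D.** Let $X$ have genus $g\ge0$ and cone points $x_1,\dots,x_r$ of orders $a_1,\dots,a_r$. Smooth line bundles on $X$ are classified by their Seifert invariants $(c;\beta_1,\dots,\beta_r)$, where $c\in\mathbb Z$, $0\le\beta_j<a_j$, and the degree is $c+\sum\beta_j/a_j$ (see [FS]). The invariants of $K$ are $(2g-2;a_1-1,\dots,a_r-1)$. An orientable Seifert manifold $Y$ over $X$ is the circle bundle of a line bundle $L$ with $\gcd(\beta_j,a_j)=1$. This condition says that $\Gamma$ acts freely on the circle bundle over $\Delta$. By Proposition 3.2, it suffices to make $L$ or $L^{-1}$ part of an admissible pair.

(1) We have $c(L)+c(L^{-1})=-r$. Replacing $L$ by $L^{-1}$ if necessary, we may assume $c\le-r/2$. Since $r\ge3$ when $g=0$, this implies $c\le2g-2$ in every genus. By hypothesis, $\deg L\ge-k/2$. If equality holds, take any holomorphic structure on $L$ and $b=0$. Otherwise let $x$ be an ordinary point, and put
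$$\mathfrak d=(2g-2-c)\,x+\sum_j(a_j-1-\beta_j)\,x_j.$$
This divisor is effective, and $K(-\mathfrak d)$ has the invariants of $L$. Take $b$ to be the inclusion.

(2) The sphere and the Poincaré sphere are quotients of $S^3$ by finite subgroups of $SU(2)$, so they are uniformizable. In all other cases $X$ is hyperbolic of genus 0, the $a_j$ are pairwise coprime, and $|\deg L|=1/A$ with $A=\prod a_j$. The number $kA$ is a positive integer. If $kA\ge2$, part (1) applies. If $kA=1$, then $L^{\pm1}$ has the degree of $K$. By coprimality the degree determines the invariants, so $Y$ is the circle bundle of $K$. The pair $(K,\mathrm{id})$ is admissible. ∎

## 4. Balls of higher dimension: Proof of Theorem A and Corollary B

Let $X$ be a closed Riemann surface of genus $g\ge2$. In place of Proposition 2.1, we use the following theorem of Simpson [Si, Theorem 1 and §8].

*Let $E=\bigoplus E^i$ be a graded holomorphic vector bundle on $X$, with a holomorphic $\theta$ mapping $E^i$ to $E^{i-1}\otimes K$. Suppose that every proper nonzero graded $\theta$-invariant subbundle has smaller slope than $E$. Then $E$ has a hermitian metric for which the $E^i$ are orthogonal and the Chern connection plus $\theta+\theta^*$ is projectively flat.*

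We also need a lemma, which is proved in Appendix A.

**Lemma 4.1.** *Let $r\ge2$ and $j>0$ be integers. There is an exact sequence of holomorphic vector bundles*
$$0\to K^{-1}\xrightarrow{\ b\ }W\to Q\to0$$
*in which $W$ has rank $r$, $Q$ has degree $j$, and both $W$ and $Q$ are semistable.*

**Proof of Theorem A.** Complex conjugation changes the sign of $\tau$, so we may assume $\tau\ge0$. The case $n=2$ is contained in Theorem C.

Let $n\ge3$. The value $\tau=0$ is taken by a Fuchsian group in $SO_0(2,1)$, acting on a totally real plane. The value $\tau=2g-2$ is taken by a Fuchsian group lifted to $SU(1,1)$, acting on a complex geodesic. Both are convex cocompact. It remains to treat
$$\tau=\frac{2j}{n+1},\qquad 0<j<(n+1)(g-1).$$

Apply Lemma 4.1 with $r=n-1$, and put $N=W^*$. Then $b$ is a section of $K\otimes N^*$, and we form $E=K\oplus\mathcal O\oplus W$ and $\theta$ as in section 2. The slope of $E$ is $\kappa=j/(n+1)>0$. The range of $j$ gives
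$$
\mathrm{slope}(W)=\frac{j-(2g-2)}{n-1}<\kappa<\frac j{n-2}=\mathrm{slope}(Q).\tag{4.1}
$$

Let $E'$ be a proper nonzero graded $\theta$-invariant subbundle.

- If $E'$ does not contain $K$, then $E'\subset\mathcal O\oplus W$. Since $W$ is semistable, its slope is at most $\max(0,\mathrm{slope}(W))<\kappa$.
- If $E'$ contains $K$, then it contains $\mathcal O$ and $b(K^{-1})$. So $E/E'$ is a nonzero quotient of $Q$, and has slope greater than $\kappa$ by (4.1). Hence $E'$ has slope less than $\kappa$.

Simpson's theorem therefore gives a metric on $E$. Multiply it by a positive function so that $f_0$ has norm 1. This changes the connection only by a scalar 1-form, and the connection now has the form (2.1). Thus $D$ is projectively flat. By Proposition 3.2 its holonomy is convex cocompact, with
$$\tau=\tfrac2{n+1}(2g-2+\deg W)=\tfrac{2j}{n+1}.\qquad\blacksquare$$

**Proof of Corollary B.** The Toledo invariant is locally constant, and its level sets are connected. Connectedness is proved in [X] for $n=2$ and in [BGGH] in general, for the moduli spaces of reductive representations. It passes to $\mathrm{Hom}(\pi_1\Sigma,PU(n,1))$, because $PU(n,1)$ is connected and every conjugacy class has a reductive representation in its closure. Now apply Theorem A and the fact that convex cocompactness is an open condition. ∎

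## 5. Parametrizing chain fibrations: Proof of Theorem E

Let $X=\Delta/\Gamma$ be a closed Riemann surface. By Proposition 3.2, $S(L,b)$ is a uniformizable chain fibration. Indeed, its fibres develop onto the chains $\partial H_z$, and its projection is locally the restriction of a holomorphic function. When $b=0$, the constant left free in $h$ is absorbed by a dilation of $L$.

Conversely, let $S$ be a chain fibration, and let $\widetilde S$ be its pullback to $\Delta$. The fibres have trivial holonomy. So the developing map is defined on $\widetilde S$, and it is equivariant for some $\rho:\Gamma\to PU(2,1)$. The fibre over $z$ develops onto the chain cut out by a positive covector $\xi(z)$. The map $[\xi]:\Delta\to P(V^*)$ is smooth and equivariant.

**Lemma 5.1.** *The map $[\xi]$ is holomorphic. If $\xi$ is a holomorphic lift and $\eta$ is the component of $\xi'$ orthogonal to $\xi$, then $\langle\eta,\eta\rangle$ has no zeros.*

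*Proof.* Locally identify $\widetilde S$ with an open subset of $S^3$. Represent its points by vectors $v$ in an affine chart, so that the components of $v$ are CR functions. By hypothesis $z$ is also a CR function, and $\xi(z)(v)=0$.

Let $Z$ be a nonvanishing tangential vector field of type $(1,0)$. Chains are transverse to the contact planes, so $Zz\ne0$ and $\xi(Zv)\ne0$.

Applying $\bar Z$ to $\xi(z)(v)=0$ shows that $\bar\partial\xi$ vanishes on the whole chain. Hence it is a multiple of $\xi$, and $[\xi]$ is holomorphic. Now take a holomorphic lift and apply $Z$. We get
$$\eta(v)\,Zz=-\xi(Zv)\neq0.$$
So $\eta$ has no zero on the chain. On the space $\ker\xi$, which has signature $(1,1)$, a covector of norm zero annihilates some null line. Therefore $\langle\eta,\eta\rangle\ne0$. ∎

**Proof of Theorem E.** Put $\lambda=-\langle\eta,\eta\rangle/\langle\xi,\xi\rangle$. Then $|\lambda|\,|dz|^2$ is a conformal metric on $X$. Split
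$$\Delta\times V^*=\ell_1\oplus\ell_0\oplus\ell_2$$
orthogonally, with $\ell_1=\mathbb C\xi$ and $\ell_0=\mathbb C\eta$. These are the graded pieces of the holomorphic flag $\mathbb C\xi\subset\mathbb C\xi+\mathbb C\xi'\subset V^*$, so they are holomorphic line bundles.

Put $L=\ell_0\otimes\ell_2^{-1}$. Scalars act trivially on $L$, so it descends to $X$. Differentiation induces an isomorphism $\ell_1\to\ell_0\otimes K$ and a holomorphic map $\ell_0\to\ell_2\otimes K$. The latter is a section $b$ of $K\otimes L^{-1}$, and the former gives
$$V^*\otimes\ell_0^{-1}=K\oplus\mathcal O\oplus L^{-1}.$$

Equip this bundle with the induced hermitian form, with the sign chosen so that $\langle f_0,f_0\rangle=-1$. Then $\langle f_1,f_1\rangle=1/\lambda$. The form is positive on $L^{-1}$, because $\ell_0$ and $\ell_2$ have opposite signs.

Consider the tensor product of the trivial connection with the Chern connection of $\ell_0^{-1}$. It is projectively flat and preserves the form. Its diagonal blocks are Chern connections. Its blocks below the diagonal are of type $(1,0)$, and equal $1$, $b$ and $0$. The remaining blocks are determined by the invariance of the form. So this connection is (2.1), with $\log\lambda$ read as $\log|\lambda|$. By (2.2),
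$$\partial\bar\partial\log|\lambda|=2\lambda-\mu.$$
If $\lambda<0$, the metric $|\lambda|\,|dz|^2$ would have positive curvature, which is impossible for $g\ge2$. Hence $\lambda>0$, and we have a solution of (2.3).

By Proposition 2.1, $(L,b)$ is admissible and this solution is the canonical one. The fibres of $\widetilde S$ and of the circle bundle of $L$ over a point $z$ develop diffeomorphically onto the same chain. Composing one developing map with the fibrewise inverse of the other gives a CR isomorphism $S\cong S(L,b)$ over $X$.

The pair $(L,b)$ was constructed canonically from $S$. Applied to $S(L,b)$, the construction returns the original pair, by (2.1) and Lemma 2.2. So the two assignments are inverse to each other.

Finally, a pair with $b\ne0$ is determined up to isomorphism by the divisor of $b$, which has degree $2g-2-\deg L\ge0$. This gives the range of $e$ and the parameter spaces in the table. ∎

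## Appendix A: A semistable extension

We prove Lemma 4.1. Put $d=j-(2g-2)$. We use two standard facts: semistable bundles of every rank and degree exist on $X$, and semistability is Zariski open in families. We shall satisfy the two semistability conditions separately, inside one irreducible family.

Let $W_0$ be semistable of rank $r$ and degree $d$. By Riemann–Roch,
$$\chi(W_0\otimes K)=j+(r-2)(g-1)>0,$$
so there is a nonzero map $b_0:K^{-1}\to W_0$. Next let $W_1=K^{-1}\oplus Q_1$, with $Q_1$ semistable of rank $r-1$ and degree $j$, and let $b_1$ be the inclusion.

Choose a line bundle $A$ so negative that both $W_i\otimes A^{-1}$ are globally generated. Then each $b_i$ extends to an injection of sheaves
$$F=K^{-1}\oplus A^{\oplus(r-1)}\longrightarrow W_i.$$
Dually, $W_0^*$ and $W_1^*$ are subsheaves of $F^*$ of the same finite colength $l=d-\deg F$.

Let $T_i$ parametrize the chains of subsheaves $F^*=S_0\supset S_1\supset\dots\supset S_i$ with quotients of length one. Then $T_{i+1}$ is a projective bundle over $T_i\times X$, so $T_l$ is irreducible. Every subsheaf of colength $l$ occurs as some $S_l$. The bundles $W_t=S_l^*$, for $t\in T_l$, form a family of rank $r$ and degree $d$. They come with maps $F\to W_t$, and hence with maps $b_t:K^{-1}\to W_t$. This family contains $(W_0,b_0)$ and $(W_1,b_1)$.

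The set of $t$ for which $W_t$ is semistable is open and nonempty. So is the set of $t$ for which $b_t$ has no zeros and has semistable cokernel. Since $T_l$ is irreducible, the two sets meet. ∎
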